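\documentclass{amsart}

\title{Existence and uniqueness of fields in stable homotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\cA}{\mathcal{A}} \newcommand{\cB}{\mathcal{B}} \newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}} \newcommand{\cH}{\mathcal{H}} \newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}} \newcommand{\cP}{\mathcal{P}} \newcommand{\cT}{\mathcal{T}}
\newcommand{\bF}{\mathbb{F}} \newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sma}{\wedge}
\DeclareMathOperator{\Perf}{Perf} \DeclareMathOperator{\Mod}{Mod}
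\DeclareMathOperator{\fp}{mod} \DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom} \DeclareMathOperator{\map}{map}
\DeclareMathOperator{\rk}{rk} \DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im} \DeclareMathOperator{\id}{id}

\begin{document}

\begin{abstract}
We show that any two $A_\infty$ fields of the same prime and height have a common extension, and that each prime and height carries a universal field which is unique up to equivalence. More generally, over any commutative $S$-algebra we classify the exact functors from a stable $\infty$-category to finite dimensional modules over a field. Up to extension such a functor is determined by its Betti numbers, and we characterize the Betti numbers that occur. The proof replaces obstruction theory by the construction of fields of fractions for certain free ring spectra. We also show that the Morava $K$-theories account for all real-valued Betti numbers on finite spectra which satisfy a K\"unneth formula.
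\end{abstract}

\maketitle

\section{Introduction}
We study the ring spectra which play the role of fields. Given a commutative $S$-algebra $R$, a \emph{field over $R$} is a nonzero $A_\infty$ $R$-algebra $K$ in which every nonzero homogeneous element of $K_*$ is invertible. We do not ask that $K_*$ be commutative. An \emph{extension} of $K$ is a map of $R$-algebras from $K$ to another field. The basic examples over $S$ are $K(0)=H\mathbb{Q}$, $K(\infty)=H\bF_p$, and the Morava $K$-theories $K(n)$ with any of the $A_\infty$ structures found by Robinson \cite{Ro}. Hopkins and Smith \cite{HS} showed that every field is, as a spectrum, a wedge of suspensions of exactly one of these, which we call its \emph{characteristic}.

Their theorem leaves the multiplication undetermined. Angeltveit \cite{An11} asked whether the multiplication on $K(n)$ is unique, and stated a positive answer over $S$.\footnote{We make no use of that statement. For $n\geq 2$ we have not been able to follow its proof, because lifting an equivalence of Postnikov sections can change the later $k$-invariants.} He also showed that uniqueness fails over $MU$ and over the completed Johnson--Wilson spectrum $\widehat{E(n)}$, and that it fails over $S$ for $2$-periodic Morava $K$-theory \cite{An08}; see also \cite{HL}. So fields in general are far from unique. Our first theorem says that all of this ambiguity disappears in an extension.

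\begin{mainthm} \label{thm:A}
Two fields over $S$ have a common extension if and only if they have the same characteristic. In each characteristic there is a universal field, and any two universal fields of the same characteristic are equivalent as $S$-algebras.
\end{mainthm}

Universal fields are defined by an extension property in \S\ref{s:proofA}. They are the analogues of large algebraically closed fields. The one of characteristic $K(n)$ receives a map from every $A_\infty$ form of Morava $K$-theory at that prime and height whose coefficient field has at most continuum many elements.

Theorem \ref{thm:A} rests on a classification that holds over every ground ring. Let $\cC$ be a small $R$-linear stable $\infty$-category, such as the category $\Perf(A)$ of perfect modules over an $R$-algebra $A$. A \emph{point} of $\cC$ is an exact $R$-linear functor $F:\cC\to\Perf(K)$, where $K$ is a field over $R$. Two points $F$ and $F'$ \emph{have a common extension} if there are extensions $K\to D\leftarrow K'$ with $F\sma_K D\simeq F'\sma_{K'}D$.

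A \emph{Betti function} on $\cC$ assigns an integer $b(X)\geq 0$ to each equivalence class of objects, in such a way that $b(\Sigma X)=b(X)$, that $b(X\vee Y)=b(X)+b(Y)$, and that for each map $f:X\to Y$ with cofiber $Z$ the number
\[ \rk f=\tfrac12\big(b(X)+b(Y)-b(Z)\big) \]
is a nonnegative integer. We say that $b$ satisfies the \emph{K\"unneth formula} if there is a Betti function $\rho$ on $\Perf(R)$ such that
\[ b(Y\sma_R X)=\rho(Y)\,b(X) \qquad\text{for all } Y\in\Perf(R),\ X\in\cC. \]
A point $F$ gives such a function, namely $b(X)=\dim_K F(X)$, with $\rho(Y)=\dim_K Y\sma_R K$. We show that nothing else is needed to construct a point, or to recognize one.

\begin{mainthm} \label{thm:B}
Let $R$ be a commutative $S$-algebra and $\cC$ a small $R$-linear stable $\infty$-category.
\begin{enumerate}
\item Two nonzero points of $\cC$ have a common extension if and only if they have the same Betti function.
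\item A nonzero Betti function on $\cC$ comes from a point if and only if it satisfies the K\"unneth formula.
\end{enumerate}
\end{mainthm}

For $\cC=\Perf(R)$, this identifies fields over $R$ up to extension with the nonzero Betti functions that are multiplicative for $\sma_R$. In particular, every homotopy associative $R$-ring spectrum whose coefficients form a graded division ring has the same Betti numbers as an $A_\infty$ field, with no evenness or regularity hypothesis on $R$. Also, the uncountably many $MU$-algebra structures on $K(n)$ found in \cite{An11} all map to one field over $MU$, and likewise over $\widehat{E(n)}$. If $R$ is an ordinary commutative field then the K\"unneth formula is automatic, so every Betti function on a dg category comes from a point.

Over the sphere even the integrality of $\rho$ is automatic. We prove the following analogue of Ostrowski's theorem on absolute values.

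\begin{mainthm} \label{thm:C}
Let $\rho$ assign a real number $\rho(X)\geq 0$ to each homotopy type of finite $p$-local spectra. Suppose that $\rho(S)=1$, that $\rho(\Sigma X)=\rho(X)$, that $\rho$ takes wedges to sums and smash products to products, and that $\rho(Y)\leq\rho(X)+\rho(Z)$ for every cofiber sequence $X\to Y\to Z$. Then $\rho(X)=\dim K(n)_*X$ for some $0\leq n\leq\infty$.
\end{mainthm}

Together, the three theorems show that these numerical axioms single out the Morava $K$-theories, as $A_\infty$ ring spectra, up to extension. We do not determine the set of $A_\infty$ structures on $K(n)$ itself, and the extensions we construct are in general large and noncommutative.

Both halves of Theorem \ref{thm:B} use the same device. We adjoin the desired structure freely, show that the resulting ring spectrum has a free ideal ring as its homotopy, and pass to a field of fractions. For uniqueness we adjoin a comparison map between two points. For existence we take the free associative algebra on a suitable pointed object. In the case of Morava $K$-theory this is the free $S$-algebra on the map of spectra $S\to K(n)$, so no multiplication has to be chosen and no obstruction group appears.

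The model for Theorem \ref{thm:B} is the theory of discrete rings due to Cohn \cite{Co} and Schofield \cite{Sc}. Schofield showed that homomorphisms from an algebra over a field to simple Artinian rings are classified, up to extension, by Sylvester rank functions. Chuang and Lazarev \cite{CL} introduced rank functions on triangulated categories, and our Betti functions are their integral rank functions. They classified the points that are Verdier quotients, which correspond to the special class of localizing rank functions. Theorem \ref{thm:B} treats all points, and it allows a ground ring with no underlying field. The K\"unneth formula cannot then be omitted, even if $b(S)=1$ (Example \ref{ex:exotic}).

We also use the link between rank functions and functor categories from \cite{Kr16,CGMZ}, and an injective object of the kind studied by Balmer, Krause and Stevenson \cite{BKS}. Our analysis of the free algebra was suggested by Lewin's Schreier technique \cite{Le} and by Kharchenko's theorem on invariants of free algebras \cite{Kh}.

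\subsection{Organization}
In \S\ref{s:fractions} we construct fields of fractions, and in \S\ref{s:unique} we use them to prove the first part of Theorem \ref{thm:B}.

In \S\ref{s:free} we study the free algebra on a pointed endofunctor. In \S\ref{s:exist} we deduce the second part of Theorem \ref{thm:B}, first for the ground ring and then in general.

In \S\ref{s:proofA} we prove Theorem \ref{thm:A}. Finally, in \S\ref{s:real} we turn to real-valued Betti numbers and prove Theorem \ref{thm:C}.

\section{Fields of fractions} \label{s:fractions}
We work with $\infty$-categories as in \cite{Lu}. Modules are right modules, functors between $R$-linear categories are exact and $R$-linear, and $[X,Y]$ denotes homotopy classes of maps. The \emph{size} of a ring spectrum $A$ is the larger of $\aleph_0$ and the cardinality of $\pi_*A$.

Every module over a field $K$ is a wedge of suspensions of $K$, and the number of summands is its \emph{dimension}. A map of $K$-modules is determined by its effect on homotopy. It is always \emph{split}, meaning that it is a projection onto a wedge summand followed by the inclusion of a wedge summand. We will also use that if $Y$ is a perfect $R$-module then $Y\vee\Sigma Y$ is a finite cell $R$-module.

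Let $\cE$ be a small $R$-linear stable $\infty$-category which is generated, as a thick subcategory, by a finite set $\cP$ of objects. For $X\in\cE$, the group $X_*=\bigoplus_{P\in\cP}[P,X]_*$ is a graded module over $\Lambda=\bigoplus_{P,P'\in\cP}[P,P']_*$. We call a $\Lambda$-module \emph{free} if it is a sum of suspensions of the modules $P_*$. We say that $(\cE,\cP)$ is a \emph{semifir} if two conditions hold:
\begin{enumerate}
\item finitely generated submodules of free modules are free;
\item the number of summands in a finitely generated free module, called its \emph{rank}, does not depend on the decomposition.
\end{enumerate}
Let $f:X\to X'$ be a map between finite wedges of suspensions of objects of $\cP$, both of rank $r$. We call $f$ \emph{full} if every finitely generated submodule of $X'_*$ containing the image of $f_*$ has rank at least $r$.

The next result is a graded and derived version of the universal field of fractions of Cohn and Schofield; compare \cite{NR,CL}. We give a direct proof.

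\begin{prop} \label{prop:fractions}
Let $(\cE,\cP)$ be a semifir in which any two objects of $\cP$ are joined by a nonzero map of degree $0$ in at least one direction. Then there are a field $D$ over $R$ and a functor $q:\cE\to\Perf(D)$ which inverts all full maps and satisfies $qP\simeq D$ for all $P\in\cP$. The size of $D$ is at most $\max(\aleph_0,|\Lambda|)$.
\end{prop}

\begin{proof}
By the first condition, the finitely presented $\Lambda$-modules form an abelian category which is closed under extensions, and each of them has a resolution $0\to F_1\to F_0\to N\to 0$ by free modules of finite rank. In particular $X_*$ is finitely presented for all $X\in\cE$. By the second condition and Schanuel's lemma, $\chi(N)=\operatorname{rank}F_0-\operatorname{rank}F_1$ is well defined and additive on short exact sequences. Realizing $F_1\to F_0$ in $\cE$ and taking the cofiber gives an object $\tilde N$ with $\tilde N_*=N$. Every homomorphism $N\to X_*$ is induced by a map $\tilde N\to X$.

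Call a finitely presented module $N$ \emph{torsion} if $\chi(N)=0$ and $\chi(N')\geq0$ for all finitely generated $N'\subset N$. The image of a map between torsion modules has $\chi\leq 0$ because it is a quotient, and $\chi\geq0$ because it is a submodule. It follows that torsion modules are closed under kernels and cokernels, and they are clearly closed under extensions. Hence the objects $X$ with $X_*$ torsion form a thick subcategory. Let $q:\cE\to\bar\cE$ be the Verdier quotient by it, which is again $R$-linear. No $P\in\cP$ is torsion, so $qP\neq0$.

If $f$ is full, then the kernel of $f_*$ is free of rank at most $0$, and the cokernel is torsion. So $q$ inverts $f$. In particular $q$ inverts each nonzero map between objects of $\cP$, and the objects $qP$ are all equivalent.

We claim that every map $\Sigma^i qP\to qP$ is zero or invertible. Such a map is represented by a diagram
\[ \Sigma^iP\xrightarrow{\ a\ } L\xleftarrow{\ s\ }P, \]
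where the cofiber $C$ of $s$ is torsion. The image of $C_*\to\Sigma P_*$ is free with $\chi\leq 0$, so it vanishes, and $0\to P_*\to L_*\to C_*\to0$ is exact. Therefore $\chi(L_*)=1$, and every finitely generated submodule of $L_*$ has $\chi\geq0$.

Suppose first that the image of $a_*$ lies in a finitely generated submodule $N$ with $\chi(N)=0$. Then $N$ is torsion and $a$ factors through $\tilde N$, so $qa=0$. Otherwise every finitely generated submodule containing the image has $\chi\geq1$. Then $a_*$ is injective with torsion cokernel, so $qa$ is invertible.

Thus the endomorphism $R$-algebra $D$ of $qP$ is a field, and $\bar\cE\simeq\Perf(D)$. The bound on its size follows by counting the diagrams above.
\end{proof}

\section{Uniqueness of points} \label{s:unique}
Extending a point does not change its Betti function, so the first part of Theorem \ref{thm:B} amounts to the following. The proof adapts Schofield's bimodule coproduct \cite{Sc}.

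\begin{theorem} \label{thm:unique}
If nonzero points $F:\cC\to\Perf(K)$ and $F':\cC\to\Perf(K')$ have the same Betti function $b$, then they have a common extension.
\end{theorem}

\begin{proof}
Extend $F$ and $F'$ to colimit preserving functors on $\Ind\cC$. The right adjoint $G$ of $F$ preserves colimits, because $F$ preserves compact objects. It is $R$-linear, because $\Mod(R)$ is generated by dualizable objects. Put
\[ \Phi=\bigvee_{i\in\bZ}\Sigma^iF'G:\Mod(K)\to\Mod(K'). \]
Let $c:F'\to F'GF\to\Phi F$ be the unit of the adjunction followed by the inclusion of the summand $i=0$. Write $N=\pi_*\Phi K$, so that $\pi_*\Phi V=\pi_*V\otimes_{K_*}N$.

Consider the $R$-linear stable $\infty$-category of triples $(V,V',\Phi V\to V')$, with $V$ a $K$-module and $V'$ a $K'$-module. Define $jV=(V,\Phi V,\id)$ and $j'V'=(0,V',0)$. Let $\cE$ be the thick subcategory generated by $P=jK$ and $P'=j'K'$. We may regard $c$ as a natural transformation $j'F'\to jF$ of functors $\cC\to\cE$.

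A $\Lambda$-module is a triple $(W,W',\phi:W\otimes_{K_*}N\to W')$ of graded modules and a $K'_*$-linear map. It is free exactly when $\phi$ is injective, and then its rank is $\dim W+\dim\operatorname{coker}\phi$. Injectivity of $\phi$ passes to submodules, so $(\cE,\{P,P'\})$ is a semifir.

We show that $c_X$ is full for each $X\in\cC$. Given a graded subspace $W\subset\pi_*FX$, choose a map of $K$-modules $FX\to Q$ which realizes the quotient by $W$. Let $U$ be the kernel of the composite
\[ \pi_*F'X\xrightarrow{\ c\ }\pi_*\Phi FX\longrightarrow\pi_*\Phi Q. \]
We claim that $\dim U\leq\dim W$. If $Z\to X$ is the fiber of the adjoint map $X\to GQ$, then $U$ is the image of $\pi_*F'Z$. Now $Z$ is a filtered colimit of objects of $\cC$, and $U$ is finite dimensional. So there is a map $g:Z_0\to X$ in $\cC$ which factors through $Z$ and for which $U$ is the image of $\pi_*F'g$. By adjunction $FZ_0\to FX\to Q$ is null, so the image of $\pi_*Fg$ lies in $W$. The images of $\pi_*Fg$ and $\pi_*F'g$ both have dimension $\rk g$, and the claim follows.

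Now suppose that a finitely generated submodule $(W,W')$ of $(jFX)_*$ contains the image of $c_X$. Its rank is
\[ \dim W+\dim W'/(W\otimes N)\ \geq\ \dim W+b(X)-\dim U\ \geq\ b(X). \]
Hence $c_X$ is full.

Taking $W=0$ and $b(X)>0$ in the claim shows that $N\neq0$. By the definition of $\Phi$ it follows that $[P',P]=N_0\neq0$, so Proposition \ref{prop:fractions} applies. The functors $qj$ and $qj'$ send $K$ and $K'$ to $D$. They are therefore given by extension of scalars along maps of $R$-algebras $K\to D\leftarrow K'$, and $qc$ is the required equivalence.
\end{proof}

\begin{cor} \label{cor:amalgam}
Let $K$ and $K'$ be fields over $R$.
\begin{enumerate}
\item Any pair of extensions $K\leftarrow K_0\to K'$ can be completed to a homotopy commutative square of fields.
\item The following are equivalent: $K$ and $K'$ have a common extension; $K\sma_RK'\neq0$; $K$ and $K'$ define the same Betti function on $\Perf(R)$.
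\item Any set of fields defining the same Betti function on $\Perf(R)$ has a common extension.
\end{enumerate}
In (1), and in (2) when $R=S$, the new field can be chosen of size at most the larger of the sizes of $K$ and $K'$.
\end{cor}

\begin{proof}
For (1), apply Theorem \ref{thm:unique} to $\cC=\Perf(K_0)$, and identify $qP'$ with $qP$ by means of $qc_{K_0}$.

For (2), a common extension $D$ receives a unital map from $K\sma_RK'$, so the first condition implies the second. If $K\sma_RK'\neq0$, then as an $R$-module it is both a wedge of suspensions of $K$ and a wedge of suspensions of $K'$. So a map of $R$-modules vanishes in $K$-homology exactly when it vanishes in $K'$-homology. Attaching a cell raises the dimension by one if the attaching map vanishes in homology, and lowers it by one otherwise. Hence the two Betti functions agree on finite cell modules, and so on $\Perf(R)$. The third condition implies the first by Theorem \ref{thm:unique}.

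Part (3) follows by transfinite induction, since a filtered colimit of fields is a field. The size bounds come from Proposition \ref{prop:fractions}, since $N$ is a sum of shifts of $\pi_*(K\sma_{K_0}K')$ or of $\pi_*(K\sma K')$.
\end{proof}

\section{The free algebra on a pointed endofunctor} \label{s:free}
Fix a nonzero Betti function $b$ on $\cC$, and write $\cM=\Ind\cC$.

\subsection{The abelian category of a Betti function} \label{ss:abelian}
Let $\Mod\cC$ be the category of additive contravariant functors from the homotopy category of $\cC$ to abelian groups. Let $y:\cM\to\Mod\cC$ be the restricted Yoneda functor. The finitely presented functors form an abelian category $\fp\cC$, and each of them is the image of $yf$ for some map $f$ in $\cC$. Homological functors on $\cC$ extend uniquely to exact functors on $\fp\cC$.

By \cite{CGMZ}, the formula $\ell(\im yf)=\rk f$ defines a function on $\fp\cC$ which is additive on short exact sequences and invariant under suspension. This gives a bijection between Betti functions and such functions with values in the nonnegative integers. The same holds for real-valued functions if the integrality conditions are dropped.

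Let $\cA$ be the quotient of $\fp\cC$ by the Serre subcategory on which $\ell$ vanishes. Every object of $\cA$ has finite length. Let $\cB=\Ind\cA$, the Grothendieck category of left exact functors $\cA^{op}\to\mathrm{Ab}$. Restriction embeds $\cB$ fully faithfully in $\Mod\cC$, and this embedding has an exact left adjoint \cite{Kr97}. Composing the left adjoint with $y$ gives a homological functor
\[ h:\cM\to\cB \]
which preserves filtered colimits. For a map $f$ in $\cC$ we have $hf=0$ exactly when $\rk f=0$.

Each object of $\cA$ is an image, a kernel and a cokernel of maps of the form $hf$ with $f$ in $\cC$. Since $\cB$ is locally noetherian, filtered colimits of injective objects are injective.

Call $Y\in\cM$ \emph{$b$-injective} if $f^*:[X',Y]\to[X,Y]$ vanishes for every map $f:X\to X'$ in $\cC$ of rank $0$. This property is preserved by suspensions, retracts, products and filtered colimits.

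\begin{lemma} \label{lem:inj}
If $Y$ is $b$-injective, then $hY$ is injective, and $[X,Y]\to\Hom(hX,hY)$ is bijective for all $X\in\cC$. There are an injective cogenerator $I$ of $\cB$ and a $b$-injective object $M$ with $[Y,M]\cong\Hom(hY,I)$, naturally in $Y\in\cM$.
\end{lemma}

\begin{proof}
The functor $\Hom(-,yY)$ on $\fp\cC$ is the exact extension of $[-,Y]$. If $Y$ is $b$-injective, it factors through an exact functor on $\cA^{op}$. So $yY$ already lies in $\cB$, which gives the bijection. Injectivity follows from exactness and Baer's criterion. For the last statement, choose any injective cogenerator $I$ and apply Brown representability.
\end{proof}

Call a colimit preserving endofunctor $W$ of $\cM$ \emph{admissible} if $h(Wf)=0$ for all maps $f$ in $\cC$ of rank $0$. In that case $hW$ extends uniquely to an exact colimit preserving endofunctor $\mathcal{W}$ of $\cB$ with $\mathcal{W}h=hW$. This construction respects composition and natural transformations.

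We say that $b$ is \emph{irreducible} if all simple objects of $\cA$ are suspensions of a single object $U$, and $\ell(U)=1$. Then $b(X)$ is the length of $hX$. The rest of this section proves the following.

\begin{prop} \label{prop:engine}
Let $b$ be irreducible. Let $H$ be a colimit preserving $R$-linear endofunctor of $\cM$, with an $R$-linear transformation $\eta:\id\to H$, such that
\begin{enumerate}
\item $H$ is admissible, and so induces an endofunctor $\cH$ of $\cB$;
\item $HX$ is $b$-injective for all $X\in\cC$;
\item $\cH U$ is injective, and $\eta:U\to\cH U$ is nonzero.
\end{enumerate}
Then $b$ is the Betti function of a point of $\cC$.
\end{prop}

\subsection{The filtration of the free algebra}
Induction on length and passage to filtered colimits show that, for all $V\in\cB$, the object $\cH V$ is injective and $V\to\cH V$ is a monomorphism. Hence $\cL=\cH/\id$ is exact. If $\bar H$ denotes the cofiber of $\eta$, then $h\bar H=\cL h$.

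Let $T$ be the free associative algebra on the pointed object $\eta:\id\to H$, in the monoidal $\infty$-category of colimit preserving $R$-linear endofunctors of $\cM$. We can form this free algebra in filtered objects, with $\id$ in filtration $0$ and $H$ in filtration $1$. Passing to the associated graded is monoidal and preserves colimits. So we obtain a multiplicative filtration
\[ \id=T_0\to H=T_1\to T_2\to\cdots\to T \]
whose associated graded is the free algebra $\bigvee_m\bar H^m$ on $\bar H$.

For each $X$, the composite $H^mX\to T_mX\to\bar H^mX$ is an epimorphism after applying $h$. Therefore
\[ 0\to hT_{m-1}X\to hT_mX\to h\bar H^mX\to0 \]
is exact, and by induction $hH^mX\to hT_mX$ is an epimorphism. It follows that each $T_m$ is admissible, and hence so is $T$.

The objects of $\cA$ are both kernels and cokernels of maps $hf$, so these exactness statements pass from the objects $hX$ to all of $\cB$. We obtain an exact colimit preserving monad $\cT$ on $\cB$, with an exhaustive multiplicative filtration by exact subfunctors $\cT_m$. The multiplication induces epimorphisms $\cH^m\to\cT_m$ and isomorphisms $\cL^m\cong\cT_m/\cT_{m-1}$.

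Every $\cT$-module $X$ is a retract of $\cH X$, so it is injective in $\cB$. Thus every short exact sequence of $\cT$-modules splits in $\cB$, and every module of the form $\cT V$ is projective. Applying $\cT$ to the socle filtration of $V$, we find:
\begin{equation} \label{eq:free}
\cT V\text{ is a direct sum of suspensions of }\cT U.
\end{equation}
If $V$ has finite length, the number of summands in this decomposition is the length $|V|$.

\subsection{Submodules and ranks}
For a subobject $V$ of a $\cT$-module $X$, we write $\cT_a\cdot V$ for the image of $\cT_aV\to X$. Then $\cT_a\cdot(\cT_{a'}\cdot V)=\cT_{a+a'}\cdot V$.

\begin{lemma} \label{lem:sub}
Every $\cT$-submodule $N\subset\cT V$ is a direct sum of suspensions of $\cT U$.
\end{lemma}

\begin{proof}
Give all submodules of $\cT V$, and their quotients, the filtration induced by $\cT_mV$. Put $N_m=N\cap\cT_mV$, and let $N^{(m)}$ be the submodule generated by $N_m$. For $j\geq m$ put $N^{(m)}_j=\cT_{j-m}\cdot N_m$.

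Let $j>m$. The object $N^{(m)}_j/N^{(m)}_{j-1}$ is a quotient of $\cL^{j-m}N_m$. Since $\cT_1\cdot N_{m-1}\subset N_m$, we have $\cT_{j-m}\cdot N_{m-1}\subset N^{(m)}_{j-1}$. So it is even a quotient of $\cL^{j-m}\gr_mN$. The composite
\[ \cL^{j-m}\gr_mN\twoheadrightarrow N^{(m)}_j/N^{(m)}_{j-1}\to\gr_j\cT V=\cL^jV \]
is obtained by applying the exact functor $\cL^{j-m}$ to the inclusion $\gr_mN\subset\cL^mV$. Hence the first map is an isomorphism and the second is a monomorphism. We conclude that, for all $j\geq m$,
\[ N^{(m)}\cap\cT_jV=N^{(m)}_j \qquad\text{and}\qquad \gr_jN^{(m)}=\cL^{j-m}\gr_mN. \]

Put $G_m=N_m/(N_m\cap N^{(m-1)})$, where $N^{(-1)}=0$. By the above, $G_m$ is the quotient of $\gr_mN$ by $\cL\gr_{m-1}N$. Also $\gr_j(N^{(m)}/N^{(m-1)})$ is $\cL^{j-m}G_m$ for $j\geq m$, and zero for $j<m$. The inclusion of $G_m$ therefore induces an isomorphism $\cT G_m\to N^{(m)}/N^{(m-1)}$, since it does so on associated graded objects. These modules are projective, so $N\cong\bigoplus_m\cT G_m$. Now apply \eqref{eq:free}.
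\end{proof}

\begin{lemma} \label{lem:rank}
If $V_0$ and $V_1$ have finite length and $\cT V_0\cong\cT V_1$ as $\cT$-modules, then $|V_0|=|V_1|$.
\end{lemma}

\begin{proof}
Let $X$ be a $\cT$-module and $V\subset X$ a subobject of finite length. The action induces a map $\cL V\to X/V$ with image $(\cT_1\cdot V)/V$. Let $Z(V)$ be its kernel, and put
\[ e(V)=|V|-|Z(V)|\in\bZ\cup\{-\infty\}. \]

Call $V'$ an \emph{enlargement} of $V$ if it has finite length and $V\subset V'\subset\cT_1\cdot V$. Then $Z(V')$ contains the kernel of $\cL V\to X/V'$, which is an extension of $V'/V$ by $Z(V)$. Hence $e(V')\leq e(V)$.

If $V$ generates $X$, then any subobject $W\subset X$ of finite length lies in an iterated enlargement of $V$. Indeed, $W\subset\cT_m\cdot V$ for some $m$, and we use induction on $m$. For $m>0$ there is a subobject $W'\subset\cT_{m-1}\cdot V$ of finite length with $W\subset\cT_1\cdot W'$. If $V'$ is an iterated enlargement containing $W'$, then $V'+W$ is one containing $W$.

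Now take $X=\cT V_0$. Then $Z(V_0)=0$, so $e(V_0)=|V_0|$. We claim that $e(V)\geq|V_0|$ whenever $V\supset V_0$. The map $\cL V\to X/V$ raises filtration by one, and on associated graded objects it is the composite
\[ \cL\gr_mV\subset\gr_{m+1}X\to\gr_{m+1}X/\gr_{m+1}V. \]
The kernel of this composite embeds in $\gr_{m+1}V$. So $|Z(V)|\leq\sum_{m\geq0}|\gr_{m+1}V|=|V|-|V_0|$, which proves the claim.

Finally, suppose that also $X\cong\cT V_1$. Choose an iterated enlargement $V$ of $V_1$ which contains $V_0$. Then $|V_1|=e(V_1)\geq e(V)\geq|V_0|$, and the result follows by symmetry.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:engine}]
The suspensions of $\cT U$ are compact projective generators of the category of $\cT$-modules. So this is the category of graded modules over the graded endomorphism ring $\Lambda$ of $\cT U$. By Lemmas \ref{lem:sub} and \ref{lem:rank}, submodules of free $\Lambda$-modules are free, and rank is well defined.

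Any $T$-module $Y$ in $\cM$ is a retract of $HY$, which is $b$-injective by (2) and passage to filtered colimits. So for $X\in\cC$, Lemma \ref{lem:inj} gives
\[ [TX,Y]_T=[X,Y]=\Hom(hX,hY)=\Hom_\cT(\cT hX,hY). \]
Thus $h$ is fully faithful on retracts of the $T$-modules $TX$.

Choose $X\in\cC$ with an epimorphism $hX\to U$. Then $\cT U$ is a summand of $\cT hX$. Splitting the corresponding idempotent of $TX$ gives a $T$-module $P$ with $hP=\cT U$ and $[P,P]_*=\Lambda$. By \eqref{eq:free} and full faithfulness, for every $X\in\cC$ the module $TX$ is a wedge of $b(X)$ suspensions of $P$.

Let $\cE$ be the thick subcategory generated by $P$ in the $R$-linear category of $T$-modules. Then $(\cE,\{P\})$ is a semifir. With $q$ as in Proposition \ref{prop:fractions}, the point $X\mapsto qTX$ has Betti function $b$.
\end{proof}

\section{Existence of points} \label{s:exist}
Suppose that $b\neq0$ satisfies the K\"unneth formula with respect to $\rho$. Then $\rho(R)=1$ and $\rho$ is multiplicative. For maps $f$ in $\cC$ and $g$ in $\Perf(R)$ we have
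\begin{equation} \label{eq:kunneth}
\rk(Y\sma_Rf)=\rho(Y)\rk f,\qquad \rk(g\sma_RX)=\rk_\rho(g)\,b(X).
\end{equation}
Every $R$-module $W$ is a filtered colimit of perfect ones, so the first formula shows that $W\sma_R-$ is admissible.

\subsection{The ground ring}

\begin{prop} \label{prop:ground}
Let $\rho$ be a multiplicative Betti function on $\Perf(R)$ with $\rho(R)=1$. Then there is a field $K$ over $R$ with $\rho(Y)=\dim_KY\sma_RK$.
\end{prop}

\begin{proof}
Take $\cC=\Perf(R)$ and $b=\rho$. The object $U=hR$ has $\ell(U)=1$, so it is simple. Since $R$ generates $\cC$, every simple object is a suspension of $U$, and $b$ is irreducible.

Let $M$ be as in Lemma \ref{lem:inj}. Since $hR\neq0$, there is a nonzero map $R\to M$. We apply Proposition \ref{prop:engine} to $H=M\sma_R-$. Condition (1) was just noted. Condition (2) follows from \eqref{eq:kunneth} and the natural isomorphism $[-,M\sma_RX]=[-\sma_RDX,M]$, where $DX$ is the dual of $X$. Condition (3) follows from Lemma \ref{lem:inj}, since $\cH U=hM$.

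We obtain a point $F:\Perf(R)\to\Perf(K)$ with $FR$ of dimension one. By $R$-linearity, $F$ is a suspension of $-\sma_RK$.
\end{proof}

\begin{remark}
Suppose that $\rho$ comes from a homotopy associative $R$-ring spectrum $E$ whose coefficients form a graded division ring. Then $E$ is $\rho$-injective, and the proof works with $E$ in place of $M$. The resulting field is a localization of the free $R$-algebra on the map $R\to E$, and it depends only on that map of $R$-modules. In particular the map of spectra $S\to K(n)$ determines a field of characteristic $K(n)$ without any further choice.
\end{remark}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Part (1) is Theorem \ref{thm:unique}, and the Betti function of a point satisfies the K\"unneth formula. Conversely, let $b\neq0$ satisfy the K\"unneth formula with respect to $\rho$. Choose a field $K$ as in Proposition \ref{prop:ground}.

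\emph{Suppose first that $b$ is irreducible.} Let $M$ and $I$ be as in Lemma \ref{lem:inj}. For $X\in\cC$, define
\[ N(X)=\map_R(K\sma_RX,M),\qquad HX=M^{N(X)}. \]
Here $\map_R$ is the mapping $R$-module and $M^{(-)}$ is the cotensor with an $R$-module. Note that $N(X)$ is a $K$-module, naturally in $X$. Evaluation and the unit of $K$ give a map $\eta:X\to HX$. The functor $H$ is exact and $R$-linear, and we extend it to $\cM$ by filtered colimits.

We claim that a map $f:X\to X'$ in $\cC$ has rank $0$ if and only if $N(f)$ is null. Since $I$ is a cogenerator, $N(f)$ is null exactly when $h(K\sma_Rf)=0$. This holds if $\rk f=0$, by admissibility. For the converse it suffices to see that $hX'\to h(K\sma_RX')$ is a monomorphism. The fiber of $R\to K$ is a filtered colimit of perfect modules $Y$. Each of the resulting maps $g:Y\to R$ vanishes in $K$-homology, so $\rk_\rho(g)=0$. By \eqref{eq:kunneth} we get $h(g\sma_RX')=0$, which proves the claim.

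We now check the hypotheses of Proposition \ref{prop:engine}. The claim gives (1). It also shows that $M^K$ is $b$-injective, because $[X,M^K]_*=\pi_*N(X)$. Since $N(X)$ is a wedge of suspensions of $K$, the object $HX$ is a product of suspensions of $M^K$. This gives (2).

For (3), write $U=\im hf$ with $f:X\to X'$. The map $N(f)$ is split, being a map of $K$-modules, and so $Hf$ is split. Hence $\cH U=\im hHf$ is a summand of the injective object $hHX'$. Since $\rk f\neq0$, there is a map from $X'$ to a suspension of $M^K$ whose composite with $f$ is nonzero. Every such map factors through $\eta_{X'}$, so $\eta_{X'}f\neq0$. By Lemma \ref{lem:inj}, the composite
\[ h(\eta_{X'}f):\ hX\twoheadrightarrow U\to\cH U\hookrightarrow hHX' \]
is nonzero. This proves (3), so $b$ comes from a point.

\emph{Now let $b$ be arbitrary.} Choose representatives $U_i$ for the simple objects of $\cA$ up to suspension. Let $b_i(X)$ be the number of composition factors of $hX$ which are suspensions of $U_i$. Each $b_i$ is an irreducible Betti function, and
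\[ b=\sum_i\ell(U_i)\,b_i, \]
where the sum is finite on each object.

Each $b_i$ satisfies the K\"unneth formula with respect to $\rho$. To see this it suffices to treat finite cell modules, and we use induction on cells. Let $Y'$ be the cofiber of $g:\Sigma^jR\to Y$, so that $\rk_\rho(g)$ is $0$ or $1$. By \eqref{eq:kunneth}, the map $h(g\sma_RX)$ is zero in the first case and a monomorphism in the second. Accordingly $b_i(Y'\sma_RX)=b_i(Y\sma_RX)\pm b_i(X)$ and $\rho(Y')=\rho(Y)\pm1$, with the same sign.

By the irreducible case, $b_i$ comes from a point $F_i$ over a field $D_i$. The K\"unneth formula forces each $D_i$ to define the Betti function $\rho$ on $\Perf(R)$. By Corollary \ref{cor:amalgam} the $D_i$ have a common extension $D$. Take $\ell(U_i)$ copies of $F_i\sma_{D_i}D$ for each $i$. Their wedge is a point with Betti function $b$.
\end{proof}

As an application we get a derived form of a consequence of Goldie's theorem, that every nonzero Noetherian ring maps to a simple Artinian ring.

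\begin{cor}
Let $A$ be a dg algebra over a commutative field $k$, and suppose that $H_*A$ is nonzero and right Noetherian as a graded ring. Then $\Perf(A)$ has a nonzero point. That is, $A$ acts on a nonzero finite dimensional module over some field over $Hk$.
\end{cor}

\begin{proof}
Take the category of finitely generated graded $H_*A$-modules, and divide out those whose Krull dimension is smaller than that of $H_*A$. Every object of the quotient has finite length. The length of $H_*X$ in it is a nonzero Betti function on $\Perf(A)$. The K\"unneth formula holds because every perfect $Hk$-module is a wedge of suspensions of $Hk$.
\end{proof}

For a discrete ring, Cohn's theorem says that every integer-valued Sylvester rank function taking the value $1$ on the ring comes from a skew field. The direct analogue is false for the sphere.

\begin{example} \label{ex:exotic}
Put $r=2p-1$, and let $\theta:H\bZ\to\Sigma^rH\bZ$ be the integral operation $\beta P^1$, with $P^1=Sq^2$ if $p=2$. Let $Z=\bigvee_{i\in\bZ}\Sigma^{ir}H\bZ$, and let $\Theta:Z\to Z$ have components $\Sigma^{ir}\theta$. The cofiber $E$ of $p+\Theta$ has a self-equivalence $v$ of degree $r$, and $\pi_*E=\bF_p[v^{\pm1}]$. The length of $E_*X$ as a graded $\bZ[v^{\pm1}]$-module is a Betti function $b$ on finite spectra, with $b(S)=1$.

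Let $X=S^0\cup_pe^1\cup e^r$, where $P^1$ is nonzero on $H^1(X;\bF_p)$. Then $\theta$ maps $H_r(X;\bZ)=\bZ$ onto $H_0(X;\bZ)=\bZ/p$. So the cokernel of $p+\Theta$ on $Z_*X$, which is a subgroup of $E_*X$, contains an element of order $p^2$. Thus $p$ acts on $E_*X$ nilpotently but nontrivially, and $0<\rk(p\cdot\id_X)<b(X)$. In a field $p$ is zero or invertible, so no positive multiple of $b$ comes from a point.
\end{example}

\section{Proof of Theorem \ref{thm:A}} \label{s:proofA}
Take $R=S$. Distinct Morava $K$-theories have zero smash product, so two fields have nonzero smash product exactly when they have the same characteristic. The first assertion of Theorem \ref{thm:A} now follows from Corollary \ref{cor:amalgam}.

For the second assertion we follow the construction of special models in model theory \cite{MV}. Fix a characteristic, and consider only fields of that characteristic. For an infinite cardinal $\mu$, call a field $\Omega$ \emph{$\mu$-closed} if the following hold:
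\begin{enumerate}
\item every field of size at most $\mu$ maps to $\Omega$;
\item for every extension $K\to L$ of fields of size at most $\mu$, every map $K\to\Omega$ extends over $L$ up to homotopy.
\end{enumerate}
Let $\beth_0=\aleph_0$ and $\beth_{m+1}=2^{\beth_m}$. A \emph{universal field} is the colimit of a sequence of extensions $\Omega_0\to\Omega_1\to\cdots$ in which $\Omega_m$ is $\beth_m$-closed and has size at most $\beth_{m+1}$.

\begin{lemma} \label{lem:closed}
Every field of size at most $2^\mu$ has a $\mu$-closed extension of size at most $2^\mu$.
\end{lemma}

\begin{proof}
An $S$-algebra of size at most $\mu$ is equivalent to a cell $S$-algebra with at most $\mu$ cells. So it is $\mu^+$-compact, there are at most $2^\mu$ such algebras up to equivalence, and each has at most $2^\mu$ homotopy classes of maps to a given $S$-algebra of size at most $2^\mu$.

A field $D$ of size at most $2^\mu$ therefore poses at most $2^\mu$ problems of the kinds (1) and (2). By Corollary \ref{cor:amalgam} and transfinite induction, all of them are solved in one extension $D'$ of size at most $2^\mu$. Iterate $D\mapsto D'$ for $\mu^+$ steps, taking colimits at limit ordinals. The colimit has size at most $2^\mu$. It is $\mu$-closed, because any map to it from a field of size at most $\mu$ factors through an earlier stage.
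\end{proof}

Starting from $K(n)$ with any $A_\infty$ structure, Lemma \ref{lem:closed} produces a universal field.

Suppose that $(\Omega_m)$ and $(\Omega'_m)$ both define universal fields. Since $\Omega'_1$ is $\beth_1$-closed, there is a map $\Omega_0\to\Omega'_1$. Since $\Omega_2$ is $\beth_2$-closed, the given map $\Omega_0\to\Omega_2$ extends over $\Omega'_1$. Since $\Omega'_3$ is $\beth_3$-closed, the given map $\Omega'_1\to\Omega'_3$ extends over $\Omega_2$. Continuing in this way we obtain a sequence of $S$-algebras
\[ \Omega_0\to\Omega'_1\to\Omega_2\to\Omega'_3\to\cdots \]
in which each composite of two consecutive maps is homotopic to the given map. Its colimit is equivalent to both universal fields. This completes the proof of Theorem \ref{thm:A}.

\section{Real-valued Betti numbers} \label{s:real}
In this section spectra are $p$-local, and $\rho$ is as in Theorem \ref{thm:C}. Write $d_n(X)=\dim K(n)_*X$. A finite spectrum $X$ has a cell structure with $d_\infty(X)$ cells, so $\rho\leq d_\infty$. We define $\rk f$ by the same formula as before. The real-valued statement in \S\ref{ss:abelian} shows that $\rk f\leq\rho(Z)$ if $f$ factors through $Z$. We also have $\rk(X\sma f)=\rho(X)\rk f$.

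The finite spectra with $\rho(X)=0$ form a proper thick subcategory. By the thick subcategory theorem \cite{HS}, there is an $n$ with $0\leq n\leq\infty$ such that $\rho(X)=0$ exactly when $d_n(X)=0$. If $n=0$ then $\rho=d_0$, because every finite spectrum is rationally equivalent to a wedge of spheres by a map of finite spectra. So assume $n>0$.

We first bound $\rho$ from below by splitting smash powers with idempotents, as in J.~Smith's construction of finite complexes.

\begin{lemma} \label{lem:lower}
If $d_n(X)=d_\infty(X)$, then $\rho(X)=d_n(X)$.
\end{lemma}

\begin{proof}
Let $X$ be any finite spectrum with $d=d_n(X)>0$. After suspending $X$ if necessary, we can find $w\geq d/2$ independent homogeneous classes in $K(n)_*X$ with the following property. If $W$ is their $\bF_p$-span, then $\Sigma_N$ acts on $W^{\otimes N}\subset K(n)_*(X^{\sma N})$ by permuting the factors. For odd $p$, take classes of even degree. For $p=2$ and $n=\infty$, take a basis. For $p=2$ and $n<\infty$, the twist map differs from the usual one by $v_nQ_{n-1}\otimes Q_{n-1}$, where $Q_{n-1}^2=0$ \cite{Wu,Na}, and we take a basis of $\ker Q_{n-1}$.

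Write $1=\sum_je_j$ as a sum of primitive orthogonal idempotents in $\bF_p[\Sigma_N]$. They remain primitive over $\bar\bF_p$. They lift to orthogonal idempotents in $\bZ_{(p)}[\Sigma_N]$, because $\mathbb{Q}$ is a splitting field for $\Sigma_N$ \cite[\S30]{CR}. Hence $X^{\sma N}\simeq\bigvee_jX_j$.

Let $t_N$ be the number of $j$ with $e_jW^{\otimes N}\neq0$. Over $\bar\bF_p$ the group algebra of $\Sigma_N$ surjects onto the $GL_w$-endomorphisms of $W^{\otimes N}$ \cite{DP}. So $t_N$ is the number of indecomposable summands of this representation of $GL_w$. By the theorem of Coulembier, Ostrik and Tubbenhauer \cite{COT}, this number satisfies $t_N^{1/N}\to w$.

For each of these $t_N$ indices we have $\rho(X_j)>0$. Since $X_j$ is a retract of $X_j\sma DX_j\sma X_j$, it follows that $\rho(X_j)\rho(DX_j)\geq1$. By the Cauchy--Schwarz inequality,
\[ \big(\rho(X)\rho(DX)\big)^N=\Big(\sum_j\rho(X_j)\Big)\Big(\sum_j\rho(DX_j)\Big)\geq t_N^2. \]
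So $\rho(X)\rho(DX)\geq d^2/4$. Applying this to the smash powers of $X$ removes the factor $4$. If $d=d_\infty(X)$, then $\rho(X)$ and $\rho(DX)$ are both at most $d$, and so both are equal to $d$.
\end{proof}

This proves Theorem \ref{thm:C} when $n=\infty$, so let $0<n<\infty$. We use the ring spectra $P(n)=BP/(p,v_1,\ldots,v_{n-1})$ and $B(n)=v_n^{-1}P(n)$, through two standard facts \cite{JW,Wu,Na}. First, $P(n)_*P(n)\to H_*(P(n);\bF_p)$ is surjective, and the target has Poincar\'e series
\[ \prod_{0\leq i<n}(1+t^{2p^i-1})\prod_{i\geq1}(1-t^{2p^i-2})^{-1}. \]
Second, for finite $X$ the $B(n)_*$-module $B(n)_*X$ is free of rank $d_n(X)$.

\begin{lemma} \label{lem:null}
If $g:Y\to Y'$ is a map of finite spectra with $K(n)_*g=0$, then $\rk g=0$.
\end{lemma}

\begin{proof}
Suppose first that the composite $Y\to Y'\to P(n)\sma Y'$ is null, so that $P(n)\sma g$ is null. Let $X_m$ be the $m$-skeleton of a minimal cell structure on $P(n)$, and let $a_m$ be its number of cells. The first fact above implies that the Atiyah--Hirzebruch spectral sequence for $K(n)_*X_m$ collapses. So $\rho(X_m)=a_m$ by Lemma \ref{lem:lower}.

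By cellular approximation there is a constant $c$ such that $X_m\sma Y\to X_{m+c}\sma Y'$ is null for all $m$. Hence $X_m\sma g$ factors through $\Sigma^{-1}(X_{m+c}/X_m)\sma Y'$, and
\[ a_m\rk g\leq(a_{m+c}-a_m)\,\rho(Y'). \]
The Poincar\'e series converges for $|t|<1$, so $a_m$ grows subexponentially and $\liminf a_{m+c}/a_m=1$. Therefore $\rk g=0$.

In general, the adjoint $S\to DY\sma Y'$ of $g$ vanishes in $K(n)$-homology. Apply the second fact to its target and its cofiber. Comparing ranks shows that it also vanishes in $B(n)$-homology, so $Y\to B(n)\sma Y'$ is null.

Choose a finite spectrum $V$ of type $n$ with a $v_n$ self-map $u$ \cite{HS}. The image of $u$ in the ring $\pi_*(P(n+1)\sma V\sma DV)$ is nilpotent in every Morava $K$-theory, because $K(n)_*P(n+1)=0$. By the nilpotence theorem \cite{HS} it is nilpotent, and so $P(n+1)\sma u^{-1}V=0$. Hence $P(n)\sma u^{-1}V\simeq B(n)\sma u^{-1}V$. By compactness, the first part of the proof now applies to $u^j\sma g$ for large $j$. The cofiber of $u^j$ has $\rho=0$, so
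\[ 0=\rk(u^j\sma g)=\rk(V\sma g)=\rho(V)\rk g. \]
Since $\rho(V)>0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We use induction on cells. Suppose that $\rho(Y)=d_n(Y)$, and let $Y'$ be the cofiber of $f:S^j\to Y$. If $K(n)_*f=0$, then $\rk f=0$ by Lemma \ref{lem:null}, and both $\rho$ and $d_n$ increase by one. Otherwise the boundary map $Y'\to S^{j+1}$ vanishes in $K(n)$-homology, so it has rank $0$, and both $\rho$ and $d_n$ decrease by one.
\end{proof}

Theorem \ref{thm:C} depends on the ground ring. For $R=H\bF_3^{tC_3}$, the category $\Perf(R)$ is the stable module category of $C_3$ over $\bF_3$. The number of indecomposable summands satisfies the analogues of all the hypotheses of Theorem \ref{thm:C}. But there is a cofiber sequence $R\to\Sigma R\to R$, and no Betti function can take the value $1$ on all three of its terms. So there is no field over this ring.

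\end{document}
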